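\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{question}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CH}{\mathbb{CH}^2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\SL}{\mathrm{SL}_2(\ZZ)}
\newcommand{\GL}{\mathrm{GL}_2(\ZZ)}
\newcommand{\CAT}{\mathrm{CAT}(-1)}

\begin{document}

\title[Automorphisms of free Burnside groups of rank two]
{Automorphisms of free Burnside groups of rank two:
Conjugate simple loops on the once-punctured torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

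\subjclass[2020]{Primary 20F50, 20F28, 20F06}

\begin{abstract}
For all sufficiently large odd $n$, we determine which primitive elements of
the free group $F_2$ become conjugate in the free Burnside group $B(2,n)$.
It follows that the kernel of $\Out(F_2)\to\Out(B(2,n))$ is the normal closure
of the $n$-th power of a Dehn twist, and that $\Out(B(r,n))$ contains a closed
hyperbolic surface group for every $r\ge2$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $F_r$ be the free group of rank $r\ge 2$, and let $F_r^n$ be the subgroup
generated by all $n$-th powers. The quotient $B(r,n)=F_r/F_r^n$ is the
{\it free Burnside group} of exponent $n$. It is infinite when $n\ge665$ is odd
(see \cite{Adian}). Since $F_r^n$ is characteristic, there is a natural homomorphism
\[
\Out(F_r)\longrightarrow \Out(B(r,n)),
\]
and it is the main source of known automorphisms of $B(r,n)$.
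For large odd $n$, Cherepanov \cite{Cherepanov} found automorphisms of infinite
order in this way, and Coulon \cite{Coulon13} found non-abelian free subgroups
of $\Out(B(r,n))$ when $r\ge3$. Coulon and Hilion \cite{CH} proved that an
exponentially growing element of $\Out(F_r)$ has infinite order in
$\Out(B(r,n))$ for all odd $n$ beyond a bound depending on that element.

In these results the automorphisms are chosen first and the exponent afterwards.
Some such restriction is necessary. The $n$-th power of a Dehn twist acts
trivially on $B(r,n)$, and products of such powers can grow exponentially.
This leaves open what happens for a fixed exponent, even in rank two.

\begin{question}\label{question}
Fix a large odd integer $n$. What is the kernel of
$\Out(F_2)\to\Out(B(2,n))$? Which simple loops on the once-punctured torus
represent conjugate elements of $B(2,n)$?
\end{question}

We answer both parts for all sufficiently large odd $n$
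(Main Theorems~\ref{main1} and \ref{main2}). The $n$-th powers of Dehn twists
account for every coincidence. Thus the image of $\Out(F_2)$ is, up to groups
of order two, the $(2,3,n)$ triangle group. To our knowledge, the kernel had
not been determined for any of the free Burnside groups known to be infinite.

The statement of Main Theorem~\ref{main1} is modeled on the work of Lee and Sakuma \cite{LS} on simple
loops in $2$-bridge link complements. There, a relator given by a simple loop
produces a group of symmetries of the Farey tessellation, and slopes in one orbit
give homotopic loops. The converse, for null-homotopic loops, is obtained by
showing that the relator satisfies a curvature condition, namely $C(4)$ and $T(4)$,
and then applying small cancellation theory. Our setting is similar, with the
$n$-th powers of all simple loops as relators. Two of these relators may share
about half of the shorter one, even after the slopes have been reduced by twists,
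so we cannot use the classical conditions. We prove a $\CAT$ condition instead,
with constants independent of $n$. The remaining Burnside relations are then
handled by the small cancellation theory of Delzant and Gromov \cite{DG}, in the
form given by Coulon \cite{Coulon16}.

Several other ingredients have earlier sources. Studying automorphisms of
$B(r,n)$ through a hyperbolic extension of $F_r$ is an idea of
Coulon \cite{Coulon13}, who used mapping tori. The quotient of $F_2$ by the $n$-th
powers of its primitive elements was studied by Bou-Rabee and Hooper \cite{BRH},
and Dlugie \cite{Dlugie} related it to the braid group on four strands.
Similar normal subgroups of complex hyperbolic lattices appear in work of
Kapovich \cite{Kapovich}. Dahmani, Hagen and Sisto \cite{DHS} proved that suitable
Dehn twist quotients of the mapping class group of the five-punctured sphere are
hyperbolic. Our metric is that of Deligne and Mostow \cite{DM} and
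Thurston \cite{Thurston}.

\section{Main result}\label{statements}

Write $F=F(a,b)$ for the free group of rank two, and put $B=B(2,n)=F/F^n$.
We regard $F$ as the fundamental group of the once-punctured torus.
By Nielsen's theorem, abelianization identifies $\Out(F)$ with $\GL$.
It also identifies the conjugacy classes of primitive elements of $F$ with the
primitive vectors of $\ZZ^2$. For a primitive vector $v$, let $w_v$ be a primitive
element with image $v$. Its conjugacy class is that of the oriented simple loop
in the direction $v$. We put $e_1=(1,0)$, so that $w_{e_1}=a$.

Let $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and let
$\Gamma_n$ be the normal closure of $T^n$ in $\SL$. It is normal in $\GL$, and it is
contained in the principal congruence subgroup $\Gamma(n)$, which is torsion-free
for $n\ge3$. The group $\Gamma_n$ acts on the Farey tessellation. For $n\ge7$, the
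quotient is combinatorially the tessellation of the hyperbolic plane by triangles
with $n$ triangles at each vertex.

The automorphism $\sigma_1\colon(a,b)\mapsto(a,ab)$ represents $T$, and
$\sigma_1^n$ induces the identity of $B$. This gives the easy half of the answer.

\begin{proposition}\label{easy}
The group $\Gamma_n$ maps trivially to $\Out(B)$. In particular, if
$v'\in\Gamma_nv$, then $w_v$ and $w_{v'}$ are conjugate in $B$.
\end{proposition}

We prove that the converse holds for large odd exponents.

\begin{maintheorem}\label{main1}
There is an integer $n_0\ge 665$ such that the following holds for every odd
$n\ge n_0$. Two primitive elements $w_v$ and $w_{v'}$ are conjugate in $B(2,n)$
if and only if $v'\in\Gamma_nv$.
\end{maintheorem}

In terms of automorphisms, this gives the following.

\begin{maintheorem}\label{main2}
Let $n\ge n_0$ be odd.
\begin{enumerate}
\item The kernel of $\Out(F)\to\Out(B(2,n))$ is $\Gamma_n$.
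\item The kernel of $\Aut(F)\to\Aut(B(2,n))$ is generated by the conjugates of
$\sigma_1^n$ and the inner automorphisms defined by elements of $F^n$.
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{cor}
Let $n\ge n_0$ be odd.
\begin{enumerate}
\item An element of $\SL$ has finite order in $\Out(B(2,n))$ if and only if it is
congruent modulo $\Gamma_n$ to a matrix whose trace has absolute value at most $2$.
\item For every $r\ge2$, the group $\Out(B(r,n))$ contains the fundamental group
of a closed orientable surface of genus at least $2$.
\end{enumerate}
\end{corollary}

In Section~\ref{presentation} we introduce a group $H$ lying between $F$ and $B$,
and we deduce Main Theorem~\ref{main2} from Main Theorem~\ref{main1}.
Section~\ref{space} describes a space on which automorphisms of $F$ act, together
with its point stabilizers. In Section~\ref{curvature} we show that a quotient of
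this space, on which $H$ acts, is $\CAT$. In Section~\ref{cancellation} we verify
the hypotheses of small cancellation theory for this action, uniformly in $n$.
Main Theorem~\ref{main1} is proved in Section~\ref{proof}, and
Corollary~\ref{cor} in Section~\ref{discussion}.

From now on, $n\ge665$ is odd. We use Adian's theorem \cite[Chapter~VI]{Adian}
that $B(r,n)$ is infinite and that the centralizer of each of its non-trivial
elements is cyclic. In particular, $B(r,n)$ has trivial center.

\section{Presentation of the automorphism group}\label{presentation}

Let $\A$ be the preimage of $\SL$ in $\Aut(F)$, and let $\pi\colon\A\to\SL$ be
the projection. We identify $f\in F$ with the inner automorphism
$x\mapsto fxf^{-1}$, so that $F=\ker\pi$. Consider the automorphisms
\[
\sigma_1\colon(a,b)\mapsto(a,ab),\quad
\sigma_2\colon(a,b)\mapsto(b^{-1}a,b),\quad
\sigma_3\colon(a,b)\mapsto(a,ba).
\]
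They satisfy the braid relations. By a theorem of Dyer, Formanek and
Grossman \cite{DFG} (see also \cite{KR}), they identify $\A$ with the quotient of
the braid group on four strands by its center.

Put $z=(\sigma_1\sigma_2\sigma_1)^2$ and $c=b^{-1}a^{-1}ba$. A direct computation
shows that $z$ is the automorphism $(a,b)\mapsto(a^{-1},b^{-1})$ followed by
conjugation by $b^{-1}a^{-1}$. Hence
\begin{equation}\label{identities}
\sigma_1\sigma_3^{-1}=a,\qquad z^2=c,\qquad
\pi(\sigma_1)=\pi(\sigma_3)=T,\qquad \pi(z)=-I.
\end{equation}
The restriction of $\pi$ to $\langle\sigma_1,\sigma_2\rangle$ is onto, and its
kernel is the central subgroup $\langle z^2\rangle$. Consequently
\begin{equation}\label{preimage}
\langle\sigma_1,\sigma_2\rangle\cap\pi^{-1}(\Gamma_n)
=\langle\, c,\ g\sigma_1^ng^{-1}\ :\ g\in\langle\sigma_1,\sigma_2\rangle\,\rangle .
\end{equation}

\begin{proof}[Proof of Main Theorem~\ref{main2} assuming Main Theorem~\ref{main1}]
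(1) One inclusion is Proposition~\ref{easy}. Suppose that $\varphi\in\GL$ maps
trivially to $\Out(B)$. It acts trivially on the abelianization $(\ZZ/n\ZZ)^2$
of $B$, so $\varphi\in\Gamma(n)$. Since $w_{\varphi e_1}$ is conjugate to $a$ in $B$,
there is $\gamma\in\Gamma_n$ with $\varphi e_1=\gamma e_1$. Then $\gamma^{-1}\varphi$
is an element of $\Gamma(n)$ fixing $e_1$, that is, a power of $T^n$.
Hence $\varphi\in\Gamma_n$.

(2) The listed automorphisms act trivially on $B$. Conversely, by (1), an
automorphism acting trivially on $B$ is a product of conjugates of $\sigma_1^{\pm n}$
and an inner automorphism $f\in F$. The image of $f$ in $B$ is central, so $f\in F^n$.
\end{proof}

Let $R$ be the normal closure in $\A$ of $\sigma_1^n$ and $c^n$, and put
\[
G=\A/R,\qquad H=FR/R .
\]
Then $\pi(R)=\Gamma_n$, and $R$ acts trivially on $B$.

\begin{lemma}\label{H}
The projection $F\to B$ factors through $H$. The elements $a$ and $c$ have order
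$n$ in $H$, and $H$ is not virtually cyclic.
\end{lemma}

\begin{proof}
An element of $F\cap R$ has central image in $B$, and so lies in $F^n$.
This proves the first assertion. We have $c^n\in R$ and
$a^n=\sigma_1^n\sigma_3^{-n}\in R$. On the other hand, $a$ and $c$ have order $n$
in the Heisenberg group over $\ZZ/n\ZZ$, which is a quotient of $B$ because $n$ is odd.
Finally, a virtually cyclic group has no infinite periodic quotient.
\end{proof}

\section{A space associated with the five-marked sphere}\label{space}

By Section~\ref{presentation}, $\A$ is the group of orientation-preserving mapping
classes of a sphere with marked points $p_1,\dots,p_5$ that fix $p_5$.
Each essential simple loop $\gamma$ on this sphere bounds a disk containing exactly
two marked points. We say that $\gamma$ has {\it type I} if $p_5$ is not one of them,
and {\it type II} otherwise. Define
\[
(\tau_\gamma,k_\gamma)=
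\begin{cases}
(\text{the half twist along }\gamma,\ n)&\text{if $\gamma$ has type I},\\
(\text{the Dehn twist along }\gamma,\ 2n)&\text{if $\gamma$ has type II}.
\end{cases}
\]
There are loops $\gamma_1,\gamma_3$ of type I and $\omega_0$ of type II with
$\tau_{\gamma_1}=\sigma_1$, $\tau_{\gamma_3}=\sigma_3$ and $\tau_{\omega_0}=z$.
The stabilizer of $\omega_0$ is $\langle\sigma_1,\sigma_2\rangle$. Up to the action
of $\A$, the sets of disjoint, non-isotopic essential loops are
\begin{equation}\label{five}
\emptyset,\quad\{\gamma_1\},\quad\{\omega_0\},\quad
\{\gamma_1,\gamma_3\},\quad\{\gamma_1,\omega_0\}.
\end{equation}
The group $R$ is generated by the elements $\tau_\gamma^{k_\gamma}$.

Let $\CH$ be the unit ball in $\mathbb{C}^2$, with coordinates $\zeta_1,\zeta_2$ and
the complex hyperbolic metric whose sectional curvatures lie in $[-4,-1]$.
We recall two results.

The first is due to Deligne and Mostow \cite{DM} (see also \cite{Thurston}).
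Give the marked points the weights
\[
(\mu_1,\dots,\mu_5)=\left(\tfrac38,\tfrac38,\tfrac38,\tfrac38,\tfrac12\right).
\]
These have sum $2$, and $(1-\mu_i-\mu_j)^{-1}$ equals $4$ if $i,j\le4$ and equals $8$
if $j=5$. Their theorem says that the moduli space $\overline{\mathcal M}_{0,5}$ of
stable curves is the quotient of $\CH$ by a cocompact lattice. The quotient map is
ramified exactly over the ten boundary divisors, with index $(1-\mu_i-\mu_j)^{-1}$
over the divisor where $p_i$ and $p_j$ collide. The metric is invariant under
permutations of $p_1,\dots,p_4$. The preimage of the boundary is a locally finite
union of complex lines. Two of these lines that meet are fixed by commuting complex
reflections, and so they are orthogonal.

The second result is due to Allcock (see \cite{ACT, Allcock}). {\it If a locally
finite union of complex lines, any two of which are disjoint or orthogonal, is
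removed from $\CH$, then the metric completion of the universal cover of the
complement is $\CAT$.}

By the first result, the Teichm\"uller space of the marked sphere is such a
universal cover. Let $X$ be its metric completion. It is obtained by adding points
over the boundary of $\overline{\mathcal M}_{0,5}$, so it is the augmented
Teichm\"uller space (see \cite{HK}). For $x\in X$, let $\Sigma(x)$ be the set of loops
pinched at $x$, and let $\A_x$ be the stabilizer of $x$. Put
$M_\gamma=\{x\in X:\gamma\in\Sigma(x)\}$.

For $k=0,1,2$, let $Y_k$ be the metric completion of the universal cover of the
complement in $\CH$ of the lines $\{\zeta_i=0\}$, $1\le i\le k$. It is $\CAT$ as well.
Let $N_i\subset Y_k$ be the preimage of $\{\zeta_i=0\}$. For $1\le i\le k$, the
argument of $\zeta_i$ lifts to a continuous function $\theta_i\colon Y_k-N_i\to\RR$.
Adding a constant to $\theta_i$ defines an isometry of $Y_k$, which we call a
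{\it rotation about $N_i$}. The facts recalled above give the following.

\begin{proposition}\label{X}
The space $X$ is a complete $\CAT$ space, and $\A$ acts on it by isometries with
compact quotient. For each $x\in X$, the following hold.
\begin{enumerate}
\item The twists $\tau_\gamma$, $\gamma\in\Sigma(x)$, are a basis of a free abelian
subgroup of finite index in $\A_x$.
\item There is an open ball $U_x$ centered at $x$ such that $gU_x\cap U_x=\emptyset$
for all $g\in\A-\A_x$, and such that $U_x$ meets $M_\gamma$ only if $\gamma\in\Sigma(x)$.
\item The ball $U_x$ is isometric to a ball in $Y_k$, $k=|\Sigma(x)|$, centered at a point
over the origin. The sets $M_\gamma$, $\gamma\in\Sigma(x)$, correspond to the sets $N_i$,
and $\tau_\gamma$ corresponds to a rotation through $\pi/4$ about the matching $N_i$.
\end{enumerate}
\end{proposition}

To see the value of the angle, note that a Dehn twist is represented by a loop around
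a boundary divisor. It therefore rotates through $2\pi/4$ for a loop of type I and
through $2\pi/8$ for a loop of type II. A half twist fixes its stratum pointwise and
rotates through half the angle of its square.

We stress that $X$, with its $\A$-action and the balls $U_x$, does not depend on $n$.
Put $R_x=\langle\tau_\gamma^{k_\gamma}:\gamma\in\Sigma(x)\rangle$.

\begin{lemma}\label{stabilizers}
For every $x\in X$, the following hold.
\begin{enumerate}
\item If $\Sigma(x)$ consists of two loops $\gamma,\gamma'$ of type I, then $F\cap\A_x$
is generated by $\tau_\gamma\tau_{\gamma'}^{-1}$, which is conjugate to $a$ in $\A$.
If $\Sigma(x)$ contains a loop $\omega$ of type II, then $F\cap\A_x$ is generated by
$\tau_\omega^2$, which is conjugate to $c$ in $\A$. Otherwise $F\cap\A_x$ is trivial.
\item $FR\cap\A_x=(F\cap\A_x)R_x$.
\item $R\cap\A_x=R_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
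We may assume that $\Sigma(x)$ is one of the sets in \eqref{five}.

(1) By \eqref{identities}, the group generated by the corresponding twists meets
$F=\ker\pi$ in $1$, $1$, $\langle c\rangle$, $\langle a\rangle$ and $\langle c\rangle$,
respectively. This intersection has finite index in $F\cap\A_x$. Since $F$ is free and
$a$ and $c$ are not proper powers, it equals $F\cap\A_x$.

(2) Let $g\in FR\cap\A_x$, so that $\pi(g)\in\Gamma(n)$. If $\gamma_1\notin\Sigma(x)$,
then $\pi(\A_x)$ is finite. Hence $\pi(g)=I$ and $g\in F$.
If $\gamma_1\in\Sigma(x)$, then $g$ preserves $\Sigma(x)$, so $g\sigma_1g^{-1}$ is
$\sigma_1$ or $\sigma_3$. Thus $\pi(g)$ commutes with $T$ and has the form $\pm T^j$.
As $\pi(g)\in\Gamma(n)$, the sign is $+$ and $n$ divides $j$. Then $\sigma_1^j\in R_x$ and
$g\sigma_1^{-j}\in F\cap\A_x$. The reverse inclusion is clear.

(3) By (2), it suffices to show that $F\cap R\cap\A_x\subset R_x$.
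By (1) and Lemma~\ref{H}, this group is trivial or is generated by
$a^n=\sigma_1^n\sigma_3^{-n}$ or by $c^n=z^{2n}$, according to the case.
In each case it lies in $R_x$.
\end{proof}

\section{A curvature condition for the quotient}\label{curvature}

Let $\bar X=X/R$, with the quotient metric, and write $\bar x$ for the image of $x\in X$.
The purpose of this section is to prove the following theorem.

\begin{theorem}\label{cat}
The space $\bar X$ is a proper $\CAT$ space, and $G$ acts on it properly and cocompactly.
\end{theorem}

We first treat the local models.

\begin{lemma}\label{local}
For $1\le i\le k$, let $\rho_i$ be the rotation of $Y_k$ about $N_i$ through an angle
$\Theta_i>24\pi$. Let $\Lambda$ be the group generated by the $\rho_i$.
Then $Y_k/\Lambda$ is a locally compact $\CAT$ space.
\end{lemma}

\begin{proof}
There is nothing to prove if $k=0$. The quotient is a complete, locally compact length
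space. We begin by bounding the winding of geodesics.

\medskip
\noindent{\bf Claim.} {\it If a geodesic segment in $Y_k$ misses $N_i$, then the values of
$\theta_i$ at its endpoints differ by less than $6\pi$.}

\begin{proof}[Proof of Claim]
For $j\ne i$, the set $N_j$ is the fixed set of $\rho_j$ and hence is convex.
So the segment splits into at most three pieces, each of which either lies in $N_j$ or
has interior disjoint from $N_j$. (If $k=1$, there is only one piece.) Each piece projects
to a geodesic segment of $\CH$. Such a segment is the projectivization of a real line
segment in $\mathbb{C}^{2,1}$. Along it, $\zeta_i$ is therefore a quotient of two
nowhere vanishing complex-valued affine functions of a real parameter. The argument of
each of these functions changes by less than $\pi$. Thus each piece contributes less
than $2\pi$.
\end{proof}

We also use the following operation. If a path meets $N_i$ at some point, we may apply a
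power of $\rho_i$ to the part of the path after that point. This changes neither the
length of the path nor its image in $Y_k/\Lambda$. For $j\ne i$, it does not change
whether the path meets $N_j$.

Let $y,y'\in Y_k$, and consider the geodesic from $y$ to $\prod\rho_i^{m_i}y'$.
If it misses $N_i$, then $|m_i|$ is bounded in terms of $y$ and $y'$ by the Claim.
If it meets $N_i$, then the operation replaces $m_i$ by $0$ without increasing the
distance. Hence the distance from $y$ to $\Lambda y'$ is attained.

Now let $q_1,\dots,q_4$ be points of $Y_k/\Lambda$, and put $q_5=q_1$.
Choose lifts $y_1,\dots,y_5$ with $d(y_j,y_{j+1})=d(q_j,q_{j+1})$, and join consecutive
lifts by geodesics to form a path $P$. Write $y_5=\prod\rho_i^{m_i}y_1$.
If $P$ misses $N_i$, then the Claim gives $|m_i|\Theta_i<24\pi$, so $m_i=0$.
If $P$ meets $N_i$, then the operation replaces $m_i$ by $0$.
We thus obtain a closed path through lifts $y_1',\dots,y_4'$ of $q_1,\dots,q_4$, whose four
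sides have lengths $d(q_j,q_{j+1})$.

The projection to $Y_k/\Lambda$ does not increase distances. Hence the quadrilateral
$(y_j')$ has the same side lengths as $(q_j)$, and its diagonals are at least as long.
Since $Y_k$ is $\CAT$, there is a quadrilateral in the real hyperbolic plane with these
side lengths and with diagonals at least as long as those of $(y_j')$.
So $Y_k/\Lambda$ satisfies the $\CAT$ four-point condition, and it is $\CAT$ by
\cite[Proposition~II.1.11]{BH}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cat}]
By Proposition~\ref{X} and Lemma~\ref{stabilizers}(3), a small ball about $\bar x$ is
isometric to a ball in $Y_k/R_x$. The generators of $R_x$ rotate through the angles
$k_\gamma\pi/4\ge n\pi/4>24\pi$. By Lemma~\ref{local}, $\bar X$ is locally compact and
locally $\CAT$. It is a complete length space, and hence it is proper.

Next we show that $\bar X$ is simply connected. Let $\tilde X\to\bar X$ be the universal
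covering. Since $X$ is simply connected, the projection $X\to\bar X$ lifts to a map
$f\colon X\to\tilde X$. For each generator $\rho=\tau_\gamma^{k_\gamma}$ of $R$, the maps $f$
and $f\circ\rho$ are lifts of the same map. They agree at a fixed point of $\rho$, so they
are equal. Thus $f$ descends to a section of the covering, which is therefore trivial.
By the Cartan--Hadamard theorem \cite[Theorem~II.4.1]{BH}, $\bar X$ is $\CAT$.

The stabilizer of $\bar x$ in $G$ is $\A_x/R_x$, which is finite. Every other element of $G$
moves the image of $U_x$ off itself. Hence the action is proper, and it is cocompact
because $\bar X/G=X/\A$.
\end{proof}

In particular, $G$ is a hyperbolic group. Each element of $G$ either is loxodromic or has
finite order and a fixed point. The elementary subgroups of $G$ are its virtually cyclic
subgroups.

\section{Small cancellation over the group $H$}\label{cancellation}

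In this section we prove that the passage from $H$ to $B$ creates no new conjugacies
between elements of finite order.

\begin{theorem}\label{conjugacy}
There is an integer $n_0\ge665$ such that, for every odd $n\ge n_0$, two elements of finite
order in $H$ whose images in $B$ are conjugate are already conjugate in $H$.
\end{theorem}

We need three lemmas on the action of $H$ on $\bar X$. Call $\bar x$ a {\it double point} if
$\Sigma(x)$ consists of two loops of type I. For a loop $\omega$ of type II, let
$\bar M_\omega$ be the image of $M_\omega$.

\begin{lemma}\label{fixed}
Let $h\in H$ be a non-trivial element of finite order. Then $\Fix(h)$ is either a single
double point or one of the sets $\bar M_\omega$. The subgroup of $H$ preserving $\Fix(h)$ is
cyclic of order $n$, and it equals the stabilizer in $H$ of each point of $\Fix(h)$.
Two non-trivial elements of $H$ with a common fixed point have the same fixed set.
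\end{lemma}

\begin{proof}
The stabilizer of $\bar x$ in $H$ is the image of $FR\cap\A_x$. By Lemmas~\ref{H} and
\ref{stabilizers}, it is cyclic of order $n$ if $\bar x$ is a double point, it is the cyclic
group of order $n$ generated by $\tau_\omega^2$ if $x\in M_\omega$, and it is trivial otherwise.

Two loops of type II are never disjoint. So the sets $M_\omega$ are pairwise disjoint, and
their images are pairwise disjoint or equal. By Proposition~\ref{X}(2), each point of
$\bar X$ has a neighborhood meeting at most one of these images. Moreover, a double point
has a neighborhood containing no other point with non-trivial stabilizer in $H$.
The set $\Fix(h)$ is convex, hence connected. It is therefore a double point, or it lies in
a single $\bar M_\omega$. In the latter case $h$ is a power of $\tau_\omega^2$, and so
$\Fix(h)=\bar M_\omega$. This also proves the last assertion.

It remains to find the subgroup of $H$ preserving $\bar M_\omega$. We may assume that
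$\omega=\omega_0$. An element of this subgroup has a lift in $FR$ which preserves
$M_{\omega_0}$, and hence preserves $\omega_0$. The lift lies in
$\langle\sigma_1,\sigma_2\rangle\cap\pi^{-1}(\Gamma_n)$. By \eqref{preimage}, its image in $G$
is a power of $c$.
\end{proof}

\begin{lemma}\label{margulis}
There is $\varepsilon>0$, independent of $n$, with the following property. For each
$\bar y\in\bar X$, the elements of $G$ that move $\bar y$ by less than $\varepsilon$ have a
common fixed point.
\end{lemma}

\begin{proof}
Since $X/\A$ is compact, there are finitely many balls $U_x$ such that the $\A$-translates
of the concentric balls of half the radius cover $X$. Let $\varepsilon$ be half the least
radius of these balls $U_x$. After translating, we may assume that $y$ lies in one of the
smaller balls, with center $x$. An element of $G$ that moves $\bar y$ by less than
$\varepsilon$ has a lift $g\in\A$ with $d(gy,y)<\varepsilon$. Then $gy\in gU_x\cap U_x$,
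and so $gx=x$.
\end{proof}

\begin{lemma}\label{overlap}
For every $\ell>0$ there is $D>0$, independent of $n$, with the following property.
If $g,h\in H$ move each of two points at distance at least $D$ by at most $\ell$, then
$g$ and $h$ commute.
\end{lemma}

\begin{proof}
Let $\beta$ be the geodesic joining the two points, parametrized by arc length with midpoint
$\beta(0)$. Put $\eta=\varepsilon/7$. In a $\CAT$ space, two geodesics whose corresponding
endpoints are within $\ell$ of each other approach each other exponentially fast away from
the ends. Hence, if $D$ is large in terms of $\ell$ and $\eta$ only, then for $f\in\{g,h\}$
there is a number $t_f$ with $|t_f|\le\ell+1$ such that
\[
d\bigl(f^{\pm1}\beta(t),\,\beta(t\pm t_f)\bigr)\le\eta
\qquad\text{whenever } |t|\le 6(\ell+1).
\]
So a word of length at most $6$ in $g$ and $h$, with both exponent sums zero, moves
$\beta(0)$ by at most $6\eta<\varepsilon$.

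Put $u=ghg^{-1}h^{-1}$, and suppose that $u\ne1$. By Lemma~\ref{margulis}, the elements $u$,
$gug^{-1}$ and $huh^{-1}$ have a common fixed point. By Lemma~\ref{fixed}, they have the same
fixed set. Hence $g$ and $h$ preserve $\Fix(u)$, and by the same lemma they lie in a cyclic
group. This contradicts $u\ne1$.
\end{proof}

We now quote the result from small cancellation theory. It is obtained by iterating the
induction step of \cite[Section~6]{Coulon16} (Proposition~6.1 there), as in the proof of the
main theorem of that section, taking the normal subgroup to be the whole group.
In the notation of \cite{Coulon16}, conditions (b)--(e) below give $e=1$, $\nu=1$, a lower
bound for $r_{inj}$ and an upper bound for the invariant $A$. The critical exponent depends
only on these bounds and on $\delta$.

\begin{theorem}[Coulon]\label{coulon}
There is a universal constant $L$ such that, for all $\delta,\varepsilon,D>0$, there is an
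integer $n_1$ with the following property. Let a group $H_0$ act properly and
non-elementarily on a $\delta$-hyperbolic geodesic space. Assume the following.
\begin{enumerate}
\item[(a)] $H_0$ has no element of order $2$.
\item[(b)] No loxodromic element normalizes a non-trivial finite subgroup.
\item[(c)] If $h$ is loxodromic and $\langle g,h^{-1}gh\rangle$ is elementary with no
loxodromic element, then $\langle g,h\rangle$ is elementary.
\item[(d)] Every loxodromic element has stable translation length at least $\varepsilon$.
\item[(e)] If $\langle g,h\rangle$ is non-elementary, then the set of points moved at most
$L\delta$ by both $g$ and $h$ has diameter at most $D$.
\end{enumerate}
Then for every odd $n\ge n_1$ there is a sequence of epimorphisms
$H_0\to H_1\to H_2\to\cdots$, with each $H_j$ acting on a hyperbolic space, such that the
following hold.
\begin{enumerate}
\item Elliptic elements of $H_j$ have elliptic images in $H_{j+1}$.
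\item Two elliptic elements of $H_j$ whose images in $H_{j+1}$ are conjugate are conjugate
in $H_j$.
\item Each element of the direct limit has order dividing $n$, or is the image of a
non-loxodromic element of $H_0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{conjugacy}]
Every $\CAT$ space is $\delta$-hyperbolic for a universal constant $\delta$.
Take $\varepsilon$ from Lemma~\ref{margulis}, and take $D$ from Lemma~\ref{overlap} with
$\ell=L\delta$. These constants do not depend on $n$. Let $n_1$ be given by
Theorem~\ref{coulon}, put $n_0=\max\{n_1,665\}$, and let $n\ge n_0$ be odd.

The action of $H$ on $\bar X$ is proper by Theorem~\ref{cat}, and it is non-elementary by
Lemma~\ref{H}. We check the remaining hypotheses.

By Lemma~\ref{fixed}, every element of finite order in $H$ has order dividing $n$.
This gives (a). A non-trivial finite subgroup fixes a point, so all its non-trivial elements
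have the same fixed set. An element normalizing the subgroup preserves this set, and
therefore has finite order by Lemma~\ref{fixed}. This gives (b).

In the situation of (c), the group $\langle g,h^{-1}gh\rangle$ is finite and so fixes a point.
If $g\ne1$, then $g$ and $h^{-1}gh$ have the same fixed set. Then $h$ preserves this set and
has finite order, a contradiction. Thus $g=1$, which gives (c).

A loxodromic element has no fixed point. By Lemma~\ref{margulis}, it moves every point by at
least $\varepsilon$. Since it translates along an axis, (d) follows.
Finally, (e) follows from Lemma~\ref{overlap}.

Apply Theorem~\ref{coulon} with $H_0=H$. The non-loxodromic elements of $H$ have order
dividing $n$, so the direct limit has exponent dividing $n$. Hence the map from $F$ to the
direct limit factors through $B$. Suppose that two elements of finite order in $H$ are
conjugate in $B$. Then they are conjugate in the direct limit, and hence in some $H_j$.
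They are elliptic at every stage by (1). Applying (2) $j$ times, we see that they are
conjugate in $H$.
\end{proof}

\section{Proof of Main Theorem~\ref{main1}}\label{proof}

Let $n_0$ be as in Theorem~\ref{conjugacy}, and let $n\ge n_0$ be odd. In view of
Proposition~\ref{easy}, we need only show that if $w_v$ and $w_{v'}$ are conjugate in $B$,
then $v'\in\Gamma_nv$.

Let $x_0\in X$ be a point with $\Sigma(x_0)=\{\gamma_1,\gamma_3\}$, so that
$F\cap\A_{x_0}=\langle a\rangle$. The group $\A$ acts transitively on the primitive elements
of $F$. Choose $g,g'\in\A$ with $g(a)=w_v$ and $g'(a)=w_{v'}$. As elements of $\A$, we then have
\[
w_v=gag^{-1},\qquad w_{v'}=g'ag'^{-1}.
\]
Moreover $\pi(g)e_1=v$ and $\pi(g')e_1=v'$. Put $x=gx_0$ and $x'=g'x_0$.
The elements $w_v$ and $w_{v'}$ have order $n$ in $H$. By Lemma~\ref{fixed}, their only fixed
points in $\bar X$ are the double points $\bar x$ and $\bar x'$, respectively.

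By Theorem~\ref{conjugacy}, there is $f\in F$ such that $fw_vf^{-1}=w_{v'}$ in $H$.
Then $f\bar x=\bar x'$, so $\rho fx=x'$ for some $\rho\in R$. Thus $g'^{-1}\rho fg$ fixes $x_0$.
It therefore normalizes $\langle a\rangle$, and its image in $\SL$ sends $e_1$ to $\pm e_1$.
Since $\pi(f)=I$, this means that
\[
\pi(\rho)v=\pm v',\qquad \pi(\rho)\in\Gamma_n .
\]

It remains to determine the sign. Conjugate elements of $B$ have the same image in the
abelianization, so $v'\equiv v\pmod n$. Also $\pi(\rho)v\equiv v\pmod n$. If the sign were
negative, we would have $2v\equiv0\pmod n$, which is impossible because $v$ is primitive.
Hence $v'=\pi(\rho)v\in\Gamma_nv$. This proves Main Theorem~\ref{main1}. \qed

\section{Relation with triangle groups and surface groups}\label{discussion}

By Main Theorem~\ref{main2}, the group $\SL/\Gamma_n$ embeds in $\Out(B)$. Its quotient by
$\{\pm I\}$ is the $(2,3,n)$ triangle group. Corollary~\ref{cor} is a consequence of this
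description.

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) An element of the triangle group has finite order if and only if it is conjugate into one
of the three cyclic vertex groups. These are the images of the subgroups of order $2$ and $3$
of the modular group and of $\langle T\rangle$. The elements of $\SL$ lying over conjugates of
these three subgroups are exactly those whose trace has absolute value at most $2$.

(2) The group $\Gamma(n)$ is the fundamental group of the modular curve $X(n)$ with its cusps
removed. The loops around the cusps represent the conjugates of $T^{\pm n}$ in $\SL$. Hence
$\Gamma(n)/\Gamma_n\cong\pi_1(X(n))$. The curve $X(n)$ has genus at least $2$ for $n\ge7$.
This settles the case $r=2$.

For $r\ge3$, let $E$ be the image in $\Aut(B)$ of
$\langle\sigma_1,\sigma_2\rangle\cap\pi^{-1}(\Gamma(n))$. By Main Theorem~\ref{main2} and
\eqref{preimage}, $E$ is a central extension of $\pi_1(X(n))$ by the group generated by
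conjugation by $c$, which has order $n$. The class of this extension lies in
$H^2(X(n);\ZZ/n\ZZ)$, and it vanishes on any connected covering of degree $n$.
So $\Aut(B)$ contains the fundamental group of such a covering surface.

Let $a,b,x_3,\dots,x_r$ be the standard generators of $B(r,n)$. Extend each
$\varphi\in\Aut(B)$ to $B(r,n)$ by fixing $x_3,\dots,x_r$. Suppose that the extension is
conjugation by $y$. Then $y$ centralizes $x_3$, so $y\in\langle x_3\rangle$ by Adian's theorem.
Applying the retraction $B(r,n)\to B$ that kills $x_3,\dots,x_r$, we find that $\varphi$ is the
identity. Thus $\Aut(B)$ embeds in $\Out(B(r,n))$, and the proof is complete.
\end{proof}

We have not estimated $n_0$, and we make no claim about even exponents. The space $X$ is
special to rank two, and our argument does not determine the kernel of
$\Out(F_r)\to\Out(B(r,n))$ for $r\ge3$.

\end{document}
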